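\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,booktabs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\fas}{\operatorname{fas}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bB}{\mathbf B}

\title{Testing Directed Acyclicity with $n^{1-\mathrm{poly}(\eps)}$ Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of finding a directed cycle in a graph that is $\eps$-far from acyclic, when only outneighbors can be queried. Czumaj, Peng, and Wang recently proved that for every $\eta>0$ there is a distance $\eps_\eta$ at which testing acyclicity takes $\Omega(n^{1-\eta})$ queries. They asked whether $o(n)$ queries suffice at a fixed distance. We show that a polynomial saving is always possible: there is a one-sided tester with $O_\eps(n^{1-\eps^C})$ queries, where $C$ is an absolute constant. The bound does not depend on the outdegree bound, which may grow with $n$, and the indegrees are arbitrary. Hence no lower bound of the form $n^{1-o(1)}$ holds at any fixed distance, and the distance $\eps_\eta$ must tend to zero at least polynomially in~$\eta$.

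The tester works in rounds. Each round either finds a cycle or reduces the growth rate of out-balls by a constant factor, while barely changing the distance from acyclicity. A round runs a depth-first search that predicts finished vertices by online learning instead of visiting them, and then rounds the predicted finishing times to an order that almost all edges respect.
\end{abstract}

\section{Introduction}

A \emph{property tester} inspects a small part of its input and decides whether the input has a given property or is far from having it~\cite{RS96,GGR98}. Bender and Ron~\cite{BR02} brought this framework to directed graphs, with acyclicity as their first example. In their \emph{incidence-lists model}, each of the $n$ vertices has a list of $d$ slots holding its outneighbors, and a query reads one slot. Incoming edges cannot be queried, so the model is also called \emph{unidirectional}.

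A graph is \emph{$\eps$-far from acyclic} if at least $\eps dn$ edges must be deleted to destroy all directed cycles. A \emph{two-sided} $\eps$-tester accepts acyclic graphs and rejects $\eps$-far graphs, each with probability at least $\frac23$. A \emph{one-sided} tester never rejects an acyclic graph, and so its task is to find a cycle.

\paragraph{Previous bounds for testing acyclicity.}
Earlier work on this problem consists of lower bounds (Table~\ref{tab}). Bender and Ron~\cite{BR02} proved that two-sided testers need $\Omega(n^{1/3})$ queries. Chen, Randolph, Servedio, and Sun~\cite{CRSS22} raised the one-sided bound from $\Omega(\sqrt n)$ to $\widetilde\Omega(n^{5/9})$. Further bounds were announced in~\cite{Yos26a} and are questioned in~\cite{CPW26}. The strongest lower bound is the following.

\begin{theorem}[Czumaj, Peng, and Wang~\cite{CPW26}]\label{thm:cpw}
For each $\eta\in(0,1)$ there is $\eps_\eta>0$ such that, for each constant $d\ge2$, two-sided $\eps_\eta$-testers for acyclicity need $\Omega(n^{1-\eta})$ queries, even on simple graphs with all indegrees and outdegrees at most $d$.
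\end{theorem}

The same paper shows that a constant number of breadth-first searches cannot test acyclicity with $o(n)$ queries. Its main open question is whether, for a fixed pair $(d,\eps)$, the complexity is $o(n)$ or $\Omega(n)$.

\begin{table}[t]
\centering
\begin{tabular}{@{}llll@{}}
\toprule
Work & Error guarantee & Distance & Queries\\
\midrule
Bender and Ron~\cite{BR02} & two-sided & a constant & $\Omega(n^{1/3})$\\
Chen et al.~\cite{CRSS22} & one-sided & a constant & $\widetilde\Omega(n^{5/9})$\\
Czumaj, Peng, Wang~\cite{CPW26} & two-sided & $\eps_\eta$ & $\Omega(n^{1-\eta})$\\
\addlinespace
Reading the input & one-sided & every $\eps$ & $dn$\\
\textbf{This work} & one-sided & every $\eps$ & $O_\eps(n^{1-\eps^C})$\\
\bottomrule
\end{tabular}
\caption{Query bounds for directed acyclicity in the unidirectional model.}
\label{tab}
\end{table}

\subsection{Our result: a polynomial saving at every distance}

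One would like to strengthen Theorem~\ref{thm:cpw} to a linear, or at least an $n^{1-o(1)}$, lower bound at a single distance. We show that every such strengthening is false, even for one-sided testers and without any restriction on the degrees.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. For every $\eps\in(0,\frac12]$ there is a randomized algorithm that makes $O_\eps(n^{1-\eps^C})$ queries to an $n$-vertex directed graph with outdegree bound $d\ge2$ and, if the graph is $\eps$-far from acyclic, finds a directed cycle with probability at least $\frac23$. The query bound is uniform in $d$, and no bound on the indegrees is assumed.
\end{theorem}

Together, Theorems~\ref{thm:cpw} and~\ref{thm:main} determine the form of the query complexity, for both error guarantees. The optimal exponent is below one at every fixed distance, uniformly in $d$, and it tends to one as $\eps\to0$. In particular, the order of the quantifiers in Theorem~\ref{thm:cpw} cannot be changed, and any valid choice of $\eps_\eta\le\frac12$ in it satisfies $\eps_\eta\le\eta^{1/C}$. We do not determine the rate at which the exponent tends to one; see Section~\ref{sec:conclusion}. We count queries only, and we have not tried to make $C$ small.

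\subsection{Related work and comments about the models}

Czumaj, Peng, and Sohler~\cite{CPS16} obtained unidirectional testers with $n^{1-\Omega(1)}$ queries for all properties that can be tested with constantly many queries when incoming edges are also available. Their transformation needs bounded indegrees, and no such constant-query tester is known for acyclicity.

The closest algorithmic result is Yoshida's recent $\widetilde O(n^{1-c})$-query tester for constraint satisfaction problems of bounded width~\cite{Yos26b}. Like ours, it stacks a constant number of local oracles whose cost exponents grow geometrically. It concerns finite domains, and it can read all constraints on a variable. Acyclicity is the constraint satisfaction problem of the infinite template $(\mathbb Q,<)$, and here each constraint is visible from one endpoint only.

We use several classical ideas. These are ball growing, in the directed form used by Seymour~\cite{Sey95}; Novikoff's mistake bound for the perceptron~\cite{Nov62}; the sample compression argument of Littlestone and Warmuth~\cite{LW86}; and the memoryless random radii of Bartal~\cite{Bar96}. Theorem~\ref{thm:repair} can be read as a rounding scheme for the linear cut problem studied in~\cite{EJTT14,CM17}. The proof of Lemma~\ref{lem:closure} is inspired by the observation of Kaimanovich and Vershik~\cite{KV83} that a distant endpoint says little about an individual step of a random walk.

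\section{Overview of the techniques}

Suppose that all out-balls of radius $\rho$ have at most $e^{\gamma\rho}$ vertices, where $\rho$ is a small multiple of $\log n$. If $\gamma\le\eps/4$, then ball growing shows that many of these balls contain a cycle, and the problem is easy. Initially we only have $\gamma=O(\log d)$. Each round of the tester passes to a subgraph in which $\gamma$ is smaller by a constant factor. A round also multiplies $\rho$ by a constant, so that the $O(\log(1/\eps))$ rounds lose a factor $\mathrm{poly}(1/\eps)$ in the exponent.

\subsection{Peeling and two barriers}

To slow the growth, we repeatedly discard the vertices whose balls contain few surviving vertices, and we label each vertex by the time at which it is discarded. If all vertices are discarded, then only a small part of each ball shares the label of its center. We would like to keep only the edges between equal labels. There are two obstacles.

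\paragraph{Barrier 1: sampling breaks even.}
If balls have $W$ vertices, then a sample of about $n/W$ vertices meets every ball, and we can peel the sample alone. But each sampled vertex needs about $W$ queries to find the others, for a total of $n$.

\paragraph{Barrier 2: the labels are not monotone.}
Dropping an edge that goes to a smaller label is harmless only if few edges go to a larger label. Approximate peeling gives no such guarantee.

\subsection{Wide distributions and a learning search}

We give every vertex $v$ a distribution $q_v$ on its ball that is as spread out, in $\ell_2$ norm, as a uniform distribution on $N^4$ vertices, but costs only about $N^3$ queries to set up. It is a mixture of smaller balls of size $N$, and a single test discards a whole ball that is too heavy.

The $\ell_2$ bound is used twice. First, a perceptron can predict the $q_v$-mass of the discarded vertices with about $n/N^4$ mistakes. Second, a depth-first search along the distributions $q_v$ closes a cycle after far fewer than $n/N^3$ steps. Whenever the search gets stuck, it has found a mistake of the perceptron. Each step and each mistake costs about $N^3$ queries, which overcomes the first barrier.

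\subsection{Repairing the labels}

For the second barrier, we raise each label to a random value that is at most the largest label within distance $R$. Memoryless radii alone would reverse each edge with probability $O(\log n/R)$. This is useless, because we cannot explore balls of radius $\log n$. Arranging the labels in a tree of depth $\sqrt{\log n}$ reduces the probability to $O(\sqrt{\log n}/R)$, and so balls of size $n^{o(1)}$ suffice.

\paragraph{Organization.}
Section~\ref{sec:prelim} contains notation and two probabilistic lemmas, which are proved in Appendix~\ref{app}. Section~\ref{sec:main} derives Theorem~\ref{thm:main} from a peeling theorem and a repair theorem. The repair theorem is proved in Section~\ref{sec:repair} and the peeling theorem in Section~\ref{sec:peel}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Model and notation}

The input $G$ has vertex set $V=[n]$ and may have loops and parallel edges. All subgraphs are spanning. The \emph{explored subgraph} consists of the edges returned by queries so far. Our tester rejects exactly when the explored subgraph has a directed cycle, so it is one-sided.

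Let $\fas(H)$ be the least number of edges whose removal makes $H$ acyclic. Two facts are immediate from the definition.
\begin{enumerate}[label=(F\arabic*)]
\item Removing all edges that enter a set $X$, or all edges that leave vertices of $X$, decreases $\fas$ by at most $d|X|$.
\item For any $\Phi:V\to\mathbb Z$, removing all edges $(u,v)$ with $\Phi(u)\ne\Phi(v)$ decreases $\fas$ by at most the number of edges with $\Phi(u)<\Phi(v)$.
\end{enumerate}
The ball $B_H(v,\rho)$ is the set of vertices that $v$ reaches in $H$ by a directed path of length at most $\rho$. We put $R=2\lceil(\log n)^{2/3}\rceil$. For a labeling $U$ of the vertices of $H$, we write
\[
 U^+(z)=\max\{U(v):v\in B_H(z,R)\}.
\]

\paragraph{Conventions.}
Until Section~\ref{sec:degree}, $d$ and $\eps$ are constants and $n\to\infty$. Thus balls of radius $R$ have $n^{o(1)}$ vertices. The parameters $M$ and $N$ are always at least a fixed positive power of $n$. ``With high probability'' means with probability $1-o(1)$. Logarithms are natural, and non-integer counts are rounded up. For functions on $V$, we write $\ip fg=\sum_zf(z)g(z)$ and $f(S)=\sum_{z\in S}f(z)$.

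An \emph{oracle of cost $K$} for a subgraph $H$ returns the $H$-edges leaving any given vertex, using at most $K$ queries that also reveal these edges. It may consult stored data and random choices fixed beforehand, but it is otherwise deterministic.

\subsection{Two probabilistic lemmas}

The first lemma is a variant of Freedman's inequality~\cite{Fre75}. The second is a birthday bound for variables with different distributions.

\begin{lemma}\label{lem:conc}
Let $X_1,X_2,\ldots\in[0,b]$ be adapted, with conditional means $\mu_i$, and let $a_i\in\{-1,0,1\}$ be predictable. For $\lambda\in(0,1]$ and $t>0$, with probability at least $1-3e^{-t}$, every $j$ satisfies
\[
 \Bigl|\sum_{i\le j}a_i(X_i-\mu_i)\Bigr|\le2\lambda\min\Bigl\{\sum_{i\le j}X_i,\sum_{i\le j}\mu_i\Bigr\}+\frac{5bt}{\lambda}.
\]
\end{lemma}

\begin{lemma}\label{lem:birthday}
Let $Y_1,Y_2,\ldots$ be finitely many independent variables in $[n]\cup\{\bot\}$, with $\Pr[Y_i=z]\le a$ for all $z\in[n]$. If $\mu=\sum_i\Pr[Y_i\ne\bot]\ge4an$, then the values other than $\bot$ are all distinct with probability at most $e^{-\mu/16}+e^{-a\mu/4}$.
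\end{lemma}

\section{Proof of the main theorem}\label{sec:main}

\subsection{The two main estimates}

\begin{definition}\label{def:bundle}
A \emph{bundle system of order $N$} in a subgraph $H$ assigns to each vertex $v$ a random set $\bB_v\subseteq V\setminus\{v\}$ of at most $N$ vertices. With $q_v(z)=\Pr[z\in\bB_v]/N$, we require the following.
\begin{enumerate}[label=(B\arabic*)]
\item Drawing $\bB_v$ reveals a directed path from $v$ to each of its elements. Making $N^2$ independent draws at $v$ and exploring $B_H(v,R)$ takes at most $N^{3.005}$ queries.
\item $\|q_v\|_\infty\le N^{-3}$ and $\|q_v\|_2^2\le N^{-4}$ for all $v$.
\item $\sum_vq_v(z)\le N^{0.01}$ for all $z$.
\end{enumerate}
\end{definition}

Each $q_v$ has total mass at most one. To \emph{sample from $q_v$}, we draw a bundle and a uniform index in $[N]$, and we return the element with that index if there is one.

\begin{theorem}[Peeling]\label{thm:peel}
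Given a bundle system of order $N\le n^{1/100}$, there is a procedure with $O(nN^{-1/3})$ queries that, with high probability, either reveals a directed cycle or defines a labeling $U:V\to[n-1]$ such that
\begin{equation}\label{eq:peel}
 q_v\bigl(\{z:U^+(z)\ge U(v)\}\bigr)\le4N^{-0.01}
\end{equation}
for all but $o(n)$ vertices $v$. Each value $U(v)$ can then be computed with $N^{3.005}$ queries.
\end{theorem}

\begin{theorem}[Monotone repair]\label{thm:repair}
For every $H$ and every $U:V\to[n-1]$, there is a random labeling $\Phi$ with $U\le\Phi\le U^+$ such that each edge $(u,v)$ of $H$ satisfies
\[
 \Pr[\Phi(u)<\Phi(v)]=O\bigl((\log n)^{-1/6}\bigr).
\]
The value $\Phi(v)$ is determined by shared random bits, the distances from $v$ to the vertices of $B_H(v,R)$, and the labels of those vertices.
\end{theorem}

\subsection{One round}

Call a subgraph $H$ \emph{$(\rho,M)$-thin} if it has an oracle of cost $M^2$ and $|B_H(v,\rho)|\le M$ for all $v$. In this case $|B_H(v,j\rho)|\le M^j$ for every $j\ge1$.

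\begin{proposition}\label{prop:round}
Let $H$ be $(\rho,M)$-thin, where $N=M^{1000}\le n^{1/100}$. With $O(nM^{-6})$ queries we can, with high probability, either reveal a directed cycle or obtain a $(6000\rho,M^{5995})$-thin subgraph $H'\subseteq H$ with $\fas(H')\ge\fas(H)-o(n)$.
\end{proposition}

\begin{proof}
For a subgraph $F\subseteq H$, let $A_F(v,z)=1/M$ if $z\in B_F(v,\rho)$, and $A_F(v,z)=0$ otherwise. This matrix describes a random walk that may die, and one step costs at most $M^3$ queries if $F$ has an oracle of cost $M^2$. We have
\begin{equation}\label{eq:mass}
 A_F^j(v,z)\ge M^{-j}\qquad\text{for all }z\in B_F(v,j\rho).
\end{equation}

\emph{Popular vertices.} For each $j\in\{1000,6000\}$, run $nN^{-0.01}\log^2n$ walks of $j$ steps of $A_H$ from uniform vertices, and let $X$ be the set of their endpoints. Since $N^{0.01}=M^{10}$, this takes $O(nM^{-6})$ queries, and $|X|=o(n)$. With high probability, $X$ contains every $z$ whose column sum in $A_H^{1000}$ or $A_H^{6000}$ exceeds $N^{0.01}$.

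Obtain $H_1$ from $H$ by removing the edges that enter $X$, and put $A=A_{H_1}\le A_H$. Then all column sums of $A^{1000}$ and $A^{6000}$ are at most $N^{0.01}$. Write $B(w)=B_{H_1}(w,1000\rho)$, so that $|B(w)|\le N$. By \eqref{eq:mass}, each vertex lies in at most $N^{1.01}$ of the balls $B(w)$.

\emph{Bundles.} Let $p_v=A^{6000}(v,\cdot)$. Fix, once and for all, a set $Z_v$ consisting of $v$ and the results of $N^3\log^2n$ independent samples from $p_v$. Say that $v$ \emph{rejects} $w$ if $B(w)$ meets $Z_v$. Each $v$ rejects at most $2N^{4.01}\log^2n$ vertices. With high probability, for all pairs $v,w$, if $p_v(B(w))>N^{-3}$ then $v$ rejects $w$.

To draw $\bB_v$, sample $w$ from $A^{5000}(v,\cdot)$. Return $B(w)$, unless the walk died or $v$ rejects $w$, in which case return $\emptyset$. Computing $Z_v$ takes $O(N^3M^3\log^2n)$ queries and each draw takes $O(NM^2)$, which gives (B1). By \eqref{eq:mass} we have $q_v\le p_v$, which gives (B3). Every bundle satisfies $q_v(\bB_v)\le p_v(\bB_v)\le N^{-3}$. Hence $\|q_v\|_\infty\le N^{-3}$ and
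\[
 \|q_v\|_2^2=\E[q_v(\bB_v)]/N\le N^{-4},
\]
which is (B2).

\emph{Splitting by labels.} Apply Theorem~\ref{thm:peel} to $H_1$. If it reveals no cycle, apply Theorem~\ref{thm:repair} to $H_1$ and $U$, with new random bits. Let $H_2$ consist of the edges of $H_1$ whose endpoints have equal $\Phi$-labels. By (F1), (F2), and Markov's inequality, $\fas(H_2)\ge\fas(H)-o(n)$ with high probability.

Let $v$ satisfy \eqref{eq:peel}, and let $z\in B_{H_2}(v,6000\rho)$. Then
\[
 U^+(z)\ge\Phi(z)=\Phi(v)\ge U(v).
\]
Choose $w\in B_{H_1}(v,5000\rho)$ with $z\in B(w)$. If $v$ does not reject $w$, then $q_v(z)\ge N^{-6}$ by \eqref{eq:mass}. By \eqref{eq:peel}, there are at most $4N^{5.99}$ such vertices $z$. Each rejected $w$ accounts for at most $N$ further vertices. Therefore
\[
 |B_{H_2}(v,6000\rho)|\le4N^{5.99}+2N^{5.01}\log^2n\le N^{5.995}=M^{5995}.
\]

\emph{The new oracle.} Obtain $H'$ from $H_2$ by removing the edges that leave every vertex $v$ with $|B_{H_2}(v,6000\rho)|>M^{5995}$. There are $o(n)$ such vertices, so $\fas(H')\ge\fas(H)-o(n)$, and all balls of radius $6000\rho$ in $H'$ have the required size. To answer a call at $v$, we explore $B_{H_2}(v,6000\rho)$. This ball has at most $N^6$ vertices, and each of them requires $n^{o(1)}$ values of $U$. The cost is at most $N^{9.01}\le(M^{5995})^2$.
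\end{proof}

\subsection{Cycles in slowly growing graphs}

\begin{lemma}\label{lem:final}
Let $H$ be $(\rho,M)$-thin, with $\log M\le\eps\rho/4$ and $\fas(H)\ge\eps dn/2$. Then $O(M^4\log n)$ queries reveal a directed cycle with high probability.
\end{lemma}

\begin{proof}
We partition $V$ into pieces. Choose an unassigned vertex $v$, and let $b_i$ be the size of its ball of radius $i$ in the subgraph induced by the unassigned vertices. Since $b_0=1$ and $b_\rho\le M$, some $i\in[\rho]$ has $b_i\le e^{\eps/4}b_{i-1}$. Make the ball of radius $i$ a piece with center $v$. Remove the edges that leave its $b_i-b_{i-1}\le\eps b_i/4$ outermost vertices, and repeat.

In total we remove at most $\eps dn/4$ edges. Every remaining edge stays in its piece or enters an earlier piece, so every remaining cycle lies in one piece. By (F1), the pieces that contain a cycle cover at least $\eps n/4$ vertices. Hence at least $\eps n/(4M)$ centers $v$ have a cycle inside $B_H(v,\rho)$. The algorithm samples $(M/\eps)\log n$ uniform vertices and calls the oracle on every vertex of their balls.
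\end{proof}

\begin{theorem}[Constant degree]\label{thm:const}
Let $d\ge2$ and $\eps\le\frac12$ be constants, and let $t=\lceil1200\log(8\log(d)/\eps)\rceil$ and $c=0.06\cdot5995^{-t}$. In an $\eps$-far graph, $O_{d,\eps}(n^{1-c})$ queries reveal a directed cycle with high probability.
\end{theorem}

\begin{proof}
Let $\rho_0$ be the largest integer such that $M_0=d^{2\rho_0}$ satisfies $M_0^{5995^t}\le n^{1/100}$. Then $G$ is $(\rho_0,M_0)$-thin. Apply Proposition~\ref{prop:round} $t$ times, with new randomness each time. Unless a cycle appears, we obtain with high probability a $(\rho_t,M_t)$-thin subgraph $H$ with $M_t\le n^{1/100}$, with $\fas(H)\ge\eps dn-o(n)$, and with
\[
 \frac{\log M_t}{\rho_t}=2\log d\,\Bigl(1-\frac1{1200}\Bigr)^t\le\frac\eps4.
\]
Now apply Lemma~\ref{lem:final}. The total number of queries is $O(nM_0^{-6}+n^{0.05})=O(n^{1-c})$.
\end{proof}

\subsection{Arbitrary outdegree}\label{sec:degree}

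We remove the dependence on $d$ by sampling slots. A single union bound would leave about $\log d$ slots per vertex, so we sample repeatedly.

\begin{lemma}\label{lem:degree}
There is an absolute constant $C_0$ with the following property. For all $d\ge2$ and $\eps\le\frac12$, we can simulate, query for query, a random graph $G'$ with outdegree bound $2\le d'\le C_0/\eps^2$ whose edges are copies of edges of $G$. If $G$ is $\eps$-far, then $G'$ is $\eps/2$-far with probability at least $0.9$.
\end{lemma}

\begin{proof}
While the current bound $d$ exceeds $C_0/\eps^2$, put $L=\log(2d+1)$ and $\Delta=\lceil8L^3/\eps\rceil$, and replace each list by $\Delta$ independent uniform slots of it. If $C_0$ is large, then $\Delta\le d^{2/3}$. Thus $L$ shrinks by a factor $\frac34$ or better in each step, and we may assume that the values $1/L$ sum to at most $0.1$.

Consider one step, applied to an $\eps'$-far graph with $\eps'\ge\eps/2$. A linear order of $V$ defines a set of \emph{backward} slots, which include the loops, and $\fas$ is the least size of such a set. This set is determined by the acyclic orientation that the order induces on the underlying simple graph.

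We bound the number of these orientations in the standard way. An acyclic orientation is determined by its outdegrees, since two orientations with equal outdegrees differ on a union of directed cycles. So there are at most $\prod_v(\deg v+1)\le(2d+1)^n=e^{Ln}$ of them, by the inequality of arithmetic and geometric means.

For each backward set, the number of sampled slots in it has mean at least $\eps'\Delta n$. By a Chernoff bound, it is below $(1-1/L)\eps'\Delta n$ with probability at most $\exp(-\eps'\Delta n/(2L^2))\le e^{-2Ln}$. Hence the new graph is $(1-1/L)\eps'$-far, except with probability $e^{-Ln}\le1/L$. Summing the losses and the failure probabilities over the steps proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:const} to $G'$, with distance $\eps/2$. Since $d'\le C_0/\eps^2$, we have $t=O(\log(1/\eps))$, and so $c\ge\eps^C$ for an absolute constant $C$. If $n$ is below a threshold depending on $\eps$, we read all of $G'$ instead. A cycle of $G'$ is a cycle of $G$.
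\end{proof}

\section{Monotone repair}\label{sec:repair}

\begin{proof}[Proof of Theorem~\ref{thm:repair}]
Let $h=\lceil\sqrt{\log_2n}\rceil$, $b=2^h$, and $R_0=R/2$. We write the numbers $0\le y<b^h$ in base $b$; they include all labels. For $y>0$, let $y^-$ be obtained from $y$ by setting its last nonzero digit to zero. Let $D_y(v)$ be the distance in $H$ from $v$ to the set $\{z:U(z)\ge y\}$. It is nondecreasing in $y$, and $D_y(u)\le D_y(v)+1$ for every edge $(u,v)$.

\emph{The labeling.} Put $p=\log(R_0bh)/R_0$. Choose $\sigma$ uniformly from $\{0,\ldots,R_0-1\}$. Independently for each $y>0$, let $\tau_y=R_0+\min\{G_y,R_0\}$, where $\Pr[G_y\ge i]=(1-p)^i$. Call $y>0$ \emph{open} for $v$ if
\[
 D_y(v)\le\tau_y\qquad\text{and}\qquad D_{y^-}(v)\le\sigma,
\]
and let $\Phi(v)$ be the largest open number.

Let $a$ and $a'$ be the largest labels in $B_H(v,\sigma)$ and $B_H(v,R_0)$, respectively. The number $a$ is open for $v$, so $\Phi(v)\ge a\ge U(v)$. Since $\tau_y\le R$, we have $\Phi(v)\le U^+(v)$, and $\Phi(v)$ depends only on the ball of radius $R$.

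Suppose that $(u,v)$ is an edge and $\Phi(u)<\Phi(v)=y$. Then $y$ is open for $v$ but not for $u$, so $D_{y^-}(v)=\sigma$ or $D_y(v)=\tau_y$. We bound the probabilities of these two events.

\emph{The first event.} Let the last nonzero digit of $y$ have weight $b^j$, and put $y'=y^-+b^{j+1}>y$. We have $y^-\le a\le a'$, and we claim that $a'<y'$. Otherwise $D_{y'}(v)\le R_0\le\tau_{y'}$. Moreover, $(y')^-$ is a multiple of $b^{j+1}$ smaller than $y'$, so $(y')^-\le y^-\le a$. Then $y'$ would be open, contrary to the choice of $y$.

Thus $y^-=b^{j+1}\lfloor a'/b^{j+1}\rfloor$ for some $0\le j<h$. Since $a'$ is not random, $D_{y^-}(v)$ lies in a fixed set of at most $h$ values. The first event therefore has probability at most $h/R_0$.

\emph{The second event.} Fix $\sigma$. Since $D_a(v)\le\sigma<\tau_a$, the event requires $y>a$. A number $y>a$ with $y^-\le a$ agrees with $a$ in all digits before its last nonzero digit, so there are at most $bh$ such candidates. Scanning them in decreasing order, $\Phi(v)$ is the first with $\tau_y\ge D_y(v)$.

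If $D_y(v)<R$, then independence and memorylessness give
\[
 \Pr[\Phi(v)=y,\ \tau_y=D_y(v)]\le p\Pr[\Phi(v)=y].
\]
If $D_y(v)\ge R$, this probability is at most $(1-p)^{R_0}\le1/(R_0bh)$. Summing over the candidates bounds the second event by $p+1/R_0$.

Both bounds are $O(\sqrt{\log n}/R_0)=O((\log n)^{-1/6})$.
\end{proof}

\section{Peeling by online learning}\label{sec:peel}

This section proves Theorem~\ref{thm:peel}. We describe the procedure, show that its estimates are accurate, and then analyze its three possible endings.

\subsection{Parameters and predictors}

Put $\ell=\lceil\log_2n\rceil+1$ and
\[
 \zeta=N^{-0.01},\quad\Lambda=N^{0.1},\quad\beta=\frac{\zeta}{4\ell},\quad\kappa=\frac{\beta N^4}{2},\quad m=nN^{-3.97},\quad r=nN^{-3.4}.
\]
Let $k$ be a constant with $N^{0.2(k-1)}\ge n^{11}$.

A \emph{sketch} of $v$ is a vector $N^{-3}\sum_{i\le N^2}\ind_{\bB_i}$, where the $\bB_i$ are independent draws of $\bB_v$. Its mean is $q_v$. Every vertex has a \emph{permanent sketch} $\hat q_v$, which is computed when it is first needed. We also choose $mN^{0.1}$ independent uniform vertices, called \emph{monitors}.

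\paragraph{Epochs.}
The procedure runs in epochs $t=1,2,\ldots$. Initially all vertices are \emph{alive}. A vertex that \emph{dies} in epoch $t$ gets the label $U(v)=t$. A vertex $z$ is \emph{live} if $B_H(z,R)$ contains an alive vertex, so the live set can only shrink.

We use the fewer than $2n$ dyadic intervals $I=\{(i-1)2^j+1,\ldots,i2^j\}\subseteq[n]$. Each number lies in at most $\ell$ of them. Let $\mathcal I_t$ be the partition of $[t-1]$ into maximal dyadic intervals, so that $|\mathcal I_t|<\ell$. Let $u_I$ be the indicator of $\{z:U^+(z)\in I\}$. This function is determined, and can be evaluated, as soon as the deaths of all epochs in $I$ have taken place.

\paragraph{Updates.}
We store functions $\hat f_I$ and $\hat g$ on $V$, all initially zero. The function $\hat f_I$ serves to predict $\ip{q_v}{u_I}$, and $\hat g$ records the total weight placed on each vertex. Put
\[
 Y=\{z:\hat g(z)<N^{1.5}\},\qquad\bar g=\min\{\hat g,N^{1.5}\},\qquad L(v)=\ip{q_v}{\bar g}.
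\]
We call $L(v)$ the \emph{load} of $v$. It never decreases, and $q_v(V\setminus Y)\le L(v)N^{-1.5}$.

An \emph{update} $(s,I,a)$, where $a=\pm1$, draws a fresh sketch $\tilde q$ of $s$. It adds $a\kappa\tilde q\ind_Y$ to $\hat f_I$ and $\kappa\tilde q\ind_Y$ to $\hat g$, and then it recomputes $Y$. For the analysis, let $f_I$ and $g$ be the functions obtained by making the same additions, on the same sets $Y$, with $q_s$ in place of $\tilde q$.

\paragraph{Tests.}
A \emph{test} of $v$ on a family $\mathcal J$ of intervals draws a fresh sketch $\tilde q$ of $v$, and stops if $\ip{\tilde q}{\bar g}>3\Lambda$. Otherwise it estimates, for each $I\in\mathcal J$, the error
\[
 e_I=\ip{q_v}{(u_I-\hat f_I)\ind_Y}.
\]
It estimates $\ip{q_v}{u_I\ind_Y}$ by an average over $N^{0.1}$ fresh samples from $q_v$, and it estimates $\ip{q_v}{\hat f_I\ind_Y}$ by $\ip{\tilde q}{\hat f_I\ind_Y}$. If some estimate of an error has absolute value at least $\beta$, the test makes the update $(v,I,a)$ for the first such $I$, where $a$ is the sign of the estimate.

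\subsection{The procedure}

During epoch $t$, the \emph{score} of $v$ is
\[
 \Bigl\langle\hat q_v,\Bigl(1-\sum_{I\in\mathcal I_t}\hat f_I\Bigr)\ind_Y\Bigr\rangle.
\]
An alive vertex is \emph{condemned} if its score is at most $3\zeta$ or $\ip{\hat q_v}{\bar g}>2\Lambda$.

The search keeps a stack of vertices. A \emph{step} from a live vertex $z$ takes the smallest alive vertex $s\in B_H(z,R)$, draws $N^{0.02}$ samples from $q_s$, and moves to the first live one. If there is none, the step is \emph{stuck at $s$}. A \emph{run} tries to make $k$ consecutive steps from the top of the stack. If it succeeds, it pushes the $k$ vertices reached, in order. If it gets stuck, it pushes nothing.

Epoch $t$ has three stages.
\begin{enumerate}
\item While some unmarked monitor $v$ is condemned, test $v$ on $\mathcal I_t$, and mark $v$ if the test makes no update.
\item All condemned vertices die. If $t>1$, so does the vertex at which epoch $t-1$ got stuck.
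\item Pop the stack while its top is not live. If the stack is empty, push an alive monitor; if there is none, \emph{finish} and give all alive vertices the label $t+1$. Then make runs until one is stuck, at $s$ say, and test $s$ on $\mathcal I_t\cup\{\{t\}\}$.
\end{enumerate}
Stage~2 makes no queries. It stores the current predictors, so that the fate of any vertex can later be computed from its permanent sketch. The procedure \emph{times out} after its $r$-th run. It \emph{aborts} rather than make more than $m$ updates or start more than $3m$ epochs.

We regard all random choices as made in advance. In particular, there is an independent sketch for each pair $(i,s)$, used if the $i$-th update is made at $s$, and similarly for the tests.

\subsection{Accuracy of the estimates}

Call a sketch $\tilde q$ of $v$ \emph{accurate} for the current predictors if either $\min\{\ip{\tilde q}{\bar g},L(v)\}>4\Lambda$, or
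\[
 |\ip{\tilde q-q_v}{\varphi}|\le N^{-0.1}\qquad\text{for }\varphi=\bar g,\ \varphi=\ind_Y,\text{ and all }\varphi=\hat f_I\ind_Y.
\]
A vertex is \emph{reliable} if its permanent sketch is accurate throughout the execution.

\begin{lemma}\label{lem:est}
With high probability, all of the following hold.
\begin{enumerate}[label=(\roman*)]
\item At all times, $|\ip{q_v}{(\hat f_I-f_I)\ind_Y}|\le N^{-0.09}$ for all $I$ and all $v$ with $L(v)\le4\Lambda$.
\item In every test, the sketch is accurate and each sample average is within $\beta/4$ of its mean.
\item Fewer than $m$ vertices are unreliable.
\item Whenever a run is stuck at $s$, the live vertices have $q_s$-mass at most $\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:conc} with $\lambda=N^{-1/4}$ and $t=\log^2n$, always to sums with one term per bundle. Its additive error is then at most $bN^{0.26}$, and its failure probability permits union bounds over polynomially many events.

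(i) One bundle of an update changes $\hat g(z)$ by at most $\kappa N^{-3}\le N$. Hence, for all $z$ and $I$ and at all times, both $|\hat g(z)-g(z)|$ and $|\hat f_I(z)-f_I(z)|$ are at most
\[
 2N^{-1/4}\min\{\hat g(z),g(z)\}+N^{1.26}.
\]
An update affects $z$ only if $\hat g(z)<N^{1.5}$ beforehand, and by (B2) it raises $g(z)$ by at most $N$. It follows that $\hat g\le2N^{1.5}$. Thus $\hat g\le2\bar g$ and $|\hat f_I-f_I|\le N^{1.3}$ everywhere.

Next, (B2) shows that one bundle changes $\ip{q_v}{\hat g}$ by at most $N\cdot N\cdot N^{-3}=N^{-1}$. Hence
\[
 |\ip{q_v}{\hat f_I-f_I}|\le4N^{-1/4}L(v)+N^{-0.74}.
\]
The vertices outside $Y$ contribute at most $N^{1.3}q_v(V\setminus Y)\le N^{-0.2}L(v)$ to this inner product. For $L(v)\le4\Lambda$, the two bounds add up to less than $N^{-0.09}$.

(ii) Fix the predictors. Each function $\varphi$ in the definition of accuracy satisfies $|\varphi|\le1+\bar g$ and $|\varphi|\le N^{1.5}$. So one bundle contributes at most $N^{-1/2}$ to $\ip{\tilde q}{|\varphi|}$. Treating the positive and negative parts of $\varphi$ separately gives
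\[
 |\ip{\tilde q-q_v}{\varphi}|\le2N^{-1/4}\bigl(1+\min\{\ip{\tilde q}{\bar g},L(v)\}\bigr)+2N^{-0.24}.
\]
Thus a sketch that is independent of the predictors is accurate with probability $1-n^{-\omega(1)}$. The sample averages are covered by Hoeffding's inequality, because $N^{0.1}\beta^2\ge N^{0.07}$. There are fewer than $n$ tests, since each test in Stage~1 makes an update or marks a monitor.

(iii) The permanent sketches are not independent of the predictors, so we use a compression argument. Fix the sketches reserved for updates. A sequence of at most $m$ triples $(s,I,a)$ then determines all successive predictors, and there are at most $n^{3m}$ such sequences. For a fixed sequence, the vertices are unreliable independently, each with probability at most $n^{-10}$ by the proof of (ii). So $m$ of them are unreliable with probability at most $n^{-9m}$. A union bound over the sequences completes the proof.

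(iv) If the live vertices have mass more than $\zeta$, then a step is stuck with probability at most $\exp(-N^{0.01})$. There are at most $kr$ steps.
\end{proof}

On these events, a test of $v$ that is not stopped has $L(v)\le4\Lambda$ and estimates each $e_I$ to within $\beta/3$. A test of a vertex with $L(v)\le2.5\Lambda$ is not stopped. Consequently:
\begin{enumerate}[label=(T\arabic*)]
\item Every update $(v,I,a)$ satisfies $a\ip{q_v}{(u_I-f_I)\ind_Y}\ge\beta/2$.
\item If $L(v)\le2.5\Lambda$ and a test of $v$ on $\mathcal J$ makes no update, then $|e_I|\le2\beta$ for all $I\in\mathcal J$.
\end{enumerate}

\subsection{Updates, epochs, and labels}

\begin{lemma}\label{lem:abort}
On the events of Lemma~\ref{lem:est}, the procedure does not abort.
\end{lemma}

\begin{proof}
\emph{Updates.} Consider the potential $\sum_I\|(u_I-f_I)\ind_Y\|_2^2$, where the sum is over the intervals that are updated at some point. Initially it is at most $n\ell$, and shrinking $Y$ cannot increase it. By (T1) and (B2), each update decreases it by at least
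\[
 \kappa\beta-\kappa^2N^{-4}=\beta^2N^4/4.
\]
So there are at most $4n\ell/(\beta^2N^4)<m$ updates.

\emph{Epochs.} Suppose that epoch $t$ gets stuck at a reliable vertex $s$. This vertex was not condemned in Stage~2, and the predictors have not changed since. Accuracy therefore gives $L(s)\le2.5\Lambda$ and
\[
 \Bigl\langle q_s,\Bigl(1-\sum_{I\in\mathcal I_t}\hat f_I\Bigr)\ind_Y\Bigr\rangle\ge3\zeta-\ell N^{-0.1}.
\]
Let $\mathcal J=\mathcal I_t\cup\{\{t\}\}$. The function $1-\sum_{I\in\mathcal J}u_I$ is the indicator of the live set, and $\hat f_{\{t\}}$ is still zero. By Lemma~\ref{lem:est}(iv),
\[
 \sum_{I\in\mathcal J}e_I\ge2\zeta-\ell N^{-0.1}>2\beta\ell.
\]
By (T2), the test of $s$ makes an update. Different epochs get stuck at different vertices, and fewer than $m$ vertices are unreliable. Hence there are at most $2m+1$ epochs.
\end{proof}

\begin{lemma}\label{lem:sound}
With high probability, if the procedure finishes, then all but $o(n)$ vertices satisfy \eqref{eq:peel}.
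\end{lemma}

\begin{proof}
By (B3), the final loads sum to at most $N^{0.01}m\kappa\le nN^{0.03}$. So at most $nN^{-0.07}$ vertices have final load above $\Lambda$. Call a vertex \emph{wrong} if it is reliable, has final load at most $\Lambda$, and violates \eqref{eq:peel}. It remains to show that $o(n)$ vertices are wrong.

\emph{No monitor is wrong.} Assume the events of Lemma~\ref{lem:est}. When the procedure finishes, every monitor $v$ has died. If $v$ died because an epoch got stuck at it, then \eqref{eq:peel} follows from Lemma~\ref{lem:est}(iv). Otherwise $v$ was marked in some epoch $t\le U(v)$.

Suppose that $v$ is reliable and has final load at most $\Lambda$. When it was marked, accuracy gave $\ip{\hat q_v}{\bar g}\le2\Lambda$, so it was condemned because its score was at most $3\zeta$. The function $1-\sum_{I\in\mathcal I_t}u_I$ is the indicator of $\{z:U^+(z)\ge t\}$. By accuracy and (T2),
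\[
 q_v\bigl(\{z:U^+(z)\ge t\}\bigr)\le3\zeta+\ell N^{-0.1}+2\beta\ell+\Lambda N^{-1.5}\le4\zeta.
\]

\emph{From monitors to all vertices.} Fix the permanent sketches and the sketches reserved for updates; these are independent of the monitors. The set of wrong vertices is then determined by a \emph{history}, which lists the updates, the epoch and stage of each update, the stuck vertices, and the number of epochs. There are $n^{O(m)}$ histories. If a fixed history has at least $nN^{-0.05}$ wrong vertices, then the monitors miss all of them with probability at most $\exp(-mN^{0.05})$. By a union bound, with high probability the actual history has fewer than $nN^{-0.05}$ wrong vertices.
\end{proof}

\subsection{Long searches close a cycle}

Each stack entry is joined to the entry above it by a nonempty explored path, by (B1) and because $s\notin\bB_s$. So a vertex that occurs twice on the stack yields a directed cycle. To find such a repetition, we condition on almost everything about the execution and keep only the interiors of the runs random.

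\begin{lemma}\label{lem:closure}
The probability that the procedure times out while the explored subgraph is acyclic is $o(1)$.
\end{lemma}

\begin{proof}
Fix all random choices except the samples drawn in runs, and consider the executions that time out. The \emph{outcome} of a run is either the vertex at which it is stuck or the sequence $z_1,\ldots,z_k$ that it pushes. In the second case, $z_1,\ldots,z_{k-1}$ is its \emph{interior}. The outcomes determine the execution, and the law of each outcome depends only on the starting vertex and the alive set.

\emph{Summaries.} A successful run is \emph{branching} if a later run starts at one of its interior stack entries, and \emph{plain} otherwise. Only the first run of an epoch can start at an interior entry, and only the last can be stuck. So all but $6m$ runs are plain.

The interior entries of a plain run either remain on the stack to the end or are popped together with its last entry. For a plain run $i$, let $D_i$ be the set of vertices that are not live when its last entry is popped. If that entry is never popped, let $D_i=V$.

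The \emph{summary} of an execution lists the type of each run, the outcome of each run that is not plain, and the last vertex of each plain run. It determines all starting vertices, all alive sets, and the sets $D_i$. Replacing the interior of a plain run $i$ by other vertices of $D_i$ changes nothing else in the execution. Hence the executions with a given summary form a product set. The probability of the summary is $\prod_i\pi_i$, where $\pi_i$ is the probability that run $i$ has one of its allowed outcomes, and given the summary, the interiors are independent.

Since $km=o(r)$, there are at most $(3n)^rn^{3km}\le n^{2r}$ summaries. Those in which more than $r/4$ plain runs have $\pi_i<n^{-10}$ thus have total probability at most $n^{2r-2.5r}$. Condition on any other summary. At least $r/2$ plain runs then have $\pi_i\ge n^{-10}$, and we consider only these.

\emph{Light vertices.} Let $W_i$ be the set of vertices that lie in the interior of run $i$ with conditional probability more than $N^{-3.5}$. Then $|W_i|\le kN^{3.5}$. Without the conditioning, (B2) and the Cauchy--Schwarz inequality show that a step lands in $W_i$ with probability at most
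\[
 N^{0.02}\cdot|W_i|^{1/2}N^{-2}\le N^{-0.2}.
\]
So the whole interior lies in $W_i$ with conditional probability at most $n^{10}N^{-0.2(k-1)}\le\frac12$.

Let $Y_i$ be the first interior vertex outside $W_i$, or $\bot$ if there is none. Lemma~\ref{lem:birthday} applies with $a=N^{-3.5}$ and $\mu\ge r/4$. Since $a\mu\ge nN^{-6.9}/4\to\infty$, with high probability $Y_i=Y_j=z$ for some $i<j$ and some vertex $z$.

\emph{The cycle.} The vertex $z$ was live during run $j$. The entries of run $i$ had therefore not been popped, because a popped vertex is never live again. So $z$ occurs twice on the stack after run $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:peel}]
By Lemmas~\ref{lem:est}--\ref{lem:closure}, with high probability the procedure either times out and reveals a cycle, or finishes with a labeling as required. The labels are at most $3m+1<n$, and computing one takes a single permanent sketch.

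It remains to count queries. Deciding whether a vertex is live, or evaluating the functions $u_I$ at it, takes $n^{o(1)}$ sketches, and hence at most $N^{3.01}$ queries. The runs thus cost $O(rN^{0.02}N^{3.01})=O(nN^{-0.37})$ queries. There are $O(mN^{0.1})$ monitors, tests, and updates, and each costs $O(N^{0.1}N^{3.01})$ queries, for a total of $O(nN^{-0.76})$.
\end{proof}

\section{Concluding remarks and open problems}\label{sec:conclusion}

Let $\delta(\eps)$ be the supremum of all $c$ such that, for every constant $d$, acyclicity has an $\eps$-tester with $O(n^{1-c})$ queries. Theorem~\ref{thm:cpw} says that $\delta(\eps)\to0$, and we have shown that $\delta(\eps)\ge\eps^C$. The distance $\eps_\eta$ constructed in~\cite{CPW26} is roughly doubly exponentially small in $1/\eta$, so a large gap remains, and we have not narrowed it from the side of the lower bound. Is $\delta(\eps)=\eps^{\Theta(1)}$?

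Our tester multiplies its cost exponent by a constant for each constant-factor reduction in growth rate. In the analysis of~\cite{CPW26}, each level of the hard instance contributes only an additive amount to the exponent. Deciding which of these two behaviors is the true one appears to be the next step. It would also be interesting to handle graphs in which only the average outdegree is bounded.

\appendix
\section{Proofs of the probabilistic lemmas}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
We have $e^x\le1+x+x^2$ for $|x|\le1$, and the conditional variance of $X_i$ is at most $b\mu_i$. So, for predictable $\theta_i\in[-1,1]$, the process
\[
 \exp\Bigl(b^{-1}\sum_{i\le j}\bigl(\theta_i(X_i-\mu_i)-\theta_i^2\mu_i\bigr)\Bigr)
\]
is a nonnegative supermartingale. It ever exceeds $e^t$ with probability at most $e^{-t}$. The choices $\theta_i=\pm\lambda a_i$ give $|\sum a_i(X_i-\mu_i)|\le\lambda\sum\mu_i+bt/\lambda$. The choice $\theta_i=-\frac12$ gives $\sum\mu_i\le2\sum X_i+4bt$. The two inequalities imply the claim.
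\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:birthday}]
Let $\nu_i(z)=\Pr[Y_i=z]$ for $z\in[n]$. Call $i$ \emph{good} if $Y_i\ne\bot$ and $\sum_{j>i}\nu_j(Y_i)\ge a$. For each $z$, the indices $i$ with $\sum_{j>i}\nu_j(z)<a$ form a final segment, and their masses $\nu_i(z)$ sum to less than $2a$. So the expected number of good indices is at least $\mu-2an\ge\mu/2$. By a Chernoff bound, there are at least $\mu/4$ of them, except with probability $e^{-\mu/16}$.

Let $S_j=\sum_{l\le j}\nu_l(\{Y_1,\ldots,Y_{l-1}\}\setminus\{\bot\})$. Since $(1-x)e^x\le1$, the process
\[
 e^{S_j}\,\ind\{\text{no vertex repeats among }Y_1,\ldots,Y_j\}
\]
is a supermartingale that starts at $1$. If no vertex repeats and at least $\mu/4$ indices are good, then the final value of $S_j$ is $\sum_{i:Y_i\ne\bot}\sum_{l>i}\nu_l(Y_i)\ge a\mu/4$. By Markov's inequality, this has probability at most $e^{-a\mu/4}$.
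\end{proof}

\end{document}
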